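\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\qq}{\mathbb{Q}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\cc}{\mathbb{C}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\hvol}{\widehat{\operatorname{vol}}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\NE}{\overline{\operatorname{NE}}}

\newtheorem{introthm}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Bounding minimal model programs]{Bounding Minimal Model Programs Via Volumes and Picard Numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We bound the number of steps of every minimal model program of an
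$\epsilon$-klt pair of general type, in any dimension. The bound depends only
on the dimension, $\epsilon$, the coefficients, the volume, and the Picard
number of a log resolution of the map to the canonical model. For a
birational morphism of smooth projective $n$-folds whose exceptional divisor
has simple normal crossings and $k$ components, we give explicit bounds for
the discrepancies and for the length of every relative minimal model program
in terms of $n$ and $k$ alone.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

This article gives a finite list of numerical invariants which bounds the
length of every minimal model program (MMP) of a pair of general type, in
any dimension. The pairs that share these invariants do not form a bounded
family, so the bound cannot be obtained by running the MMP in families.

Moraga~\cite{Mor} asked which invariants of a variety control the length of
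its MMP. For $\epsilon$-klt surface pairs of general type with standard
coefficients, he showed that $\epsilon$ and $4c_2-c_1^2$ suffice. On a
surface every step lowers the Picard number. From dimension three on one
must also count flips. For smooth threefolds the Picard number still gives
a bound~\cite{CZ14}. Han, Liu and Zhuang~\cite{HLZ25} found explicit bounds
for several classes of pairs of dimension at most four, in terms of
topological invariants and degrees on a log resolution. In arbitrary
dimension, Han, Qi and Zhuang~\cite{HQZ25} bounded the Cartier indices along
the MMP of a given klt pair of general type. Building on this,
Hashizume~\cite{Has26} proved that every such MMP terminates, with a bound
that depends on the pair. The number of minimal models of a smooth variety
of general type is bounded in terms of its dimension and volume, by
Martinelli, Schreieder and Tasin~\cite{MST20}.

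We work over $\cc$. Fix integers $n\geq 2$ and $m,\rho\geq 1$, and real
numbers $R>0$ and $\epsilon\in(0,1)$. Let $\mathcal{F}(n,m,\epsilon,R,\rho)$
be the class of projective $\qq$-factorial $\epsilon$-klt pairs $(X,\Delta)$
of dimension $n$ such that
\begin{itemize}
\item $m\Delta$ is an integral divisor,
\item $0<\vol(K_X+\Delta)\leq R$, and
\item the map from $X$ to the canonical model of $(X,\Delta)$ has a log
resolution of Picard number at most $\rho$.
\end{itemize}
The volume is the Chern number $c_1^n$ of the canonical model. Every
projective $\qq$-factorial klt pair of general type of dimension $n$ with
rational coefficients belongs to one of these classes.

\begin{introthm}\label{main}
There is an integer $N=N(n,m,\epsilon,R,\rho)$ such that, for every
$(X,\Delta)\in\mathcal{F}(n,m,\epsilon,R,\rho)$, every $(K_X+\Delta)$-MMP has
fewer than $N$ steps. Moreover, at most $N$ marked models occur in all these
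programs together, and on each of them $NF$ is Cartier for every Weil
divisor $F$.
\end{introthm}

Over a smooth base no volume is needed, and the constants are explicit.

\begin{introthm}\label{relative}
Let $X\to Y$ be a birational morphism of smooth projective $n$-folds whose
exceptional divisor has simple normal crossings and $k\geq1$ components.
Let $a_1\leq\dots\leq a_k$ be their discrepancies. Put
\[
M=2^{k-1}(n-1)+1,\qquad g=\bigl(4nM\cdot(M^n)!+1\bigr)^k .
\]
\begin{enumerate}
\item We have $a_j\leq n-1+a_1+\dots+a_{j-1}$ for all $j$. In particular
$a_k\leq M-1$.
\item On every model in a $K_X$-MMP over $Y$, every Weil divisor has Cartier
index at most $M^n$ at each point.
\item Every $K_X$-MMP over $Y$ has fewer than $2^g(g+1)^g$ steps.
\end{enumerate}
\end{introthm}

The terminology is fixed in Definitions~\ref{logres} and~\ref{models}. The
morphism in Theorem~\ref{relative} is not assumed to factor into blow ups,
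and we make no assumption on the singularities of the intermediate models.

The proof starts from Batyrev's stringy $E$-function. We show that its
invariance forbids large gaps between consecutive log discrepancies on a log
resolution (Lemma~\ref{gap}). Hence the number of exceptional divisors bounds
the ratio between the log discrepancies of the canonical model and those of
$X$. We then bound the local volumes along the MMP, following the idea
of~\cite{HQZ25}, and count the numerical classes of the contracted curves.
N\'eron--Severi lattices need not have bounded generators in a bounded
family, so we make this count in integral homology
(Lemmas~\ref{integral} and~\ref{lattice}). The strategy of recording the
steps by their numerical classes, and of recovering each model by reversing
a short MMP, is Hashizume's~\cite{Has26}. We prove the quantitative form
that we need in Lemma~\ref{count}.

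Theorem~\ref{main} does not give a bound in terms of the topology of $X$
alone: it uses the Picard number of a log resolution. We do not know whether
$\rho(X)$ suffices when $X$ is smooth. Remark~\ref{last} isolates what is
missing.

\section{Preliminaries}

Here we fix notation and state the results that we quote. For the basic
theorems of the MMP we refer to~\cite{KM98} and~\cite{BCHM}.

\begin{definition}
A \emph{pair} $(X,\Delta)$ consists of a normal variety and an effective
$\qq$-divisor such that $K_X+\Delta$ is $\qq$-Cartier. A \emph{valuation}
will always be one of the form $v=\ord_E$, with $E$ a prime divisor on or
over $X$. We write $A_{X,\Delta}(v)$ or $A_{X,\Delta}(E)$ for its log
discrepancy, and just $A_X$ when the boundary is understood. The pair is
\emph{$\epsilon$-klt} if $A_X(v)>\epsilon$ for all $v$. We denote by
$|D|_\qq$ the set of effective $\qq$-divisors that are $\qq$-linearly
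equivalent to $D$.
\end{definition}

\begin{definition}\label{logres}
A \emph{log resolution} of a projective pair $(Y,\Delta_Y)$ is a birational
morphism $W\to Y$ from a smooth projective variety such that the union of the
exceptional locus and the strict transform of $\Delta_Y$ is a simple normal
crossing divisor $E=\sum E_i$. We call $E$ its \emph{boundary}.

If $(Y,\Delta_Y)$ is the canonical model of a klt pair $(X,\Delta)$ of
general type, a \emph{log resolution of $X\dashrightarrow Y$} is a log
resolution of $(Y,\Delta_Y)$ that dominates $X$. The map $X\dashrightarrow Y$
extracts no divisors, so $E$ also contains the strict transform of $\Delta$
and the divisors exceptional over $X$. Therefore, for $V=X$ and for $V=Y$,
\begin{equation}\label{snc}
A_V(v)=A_{W,E}(v)+\sum_i A_V(E_i)\,v(E_i),\qquad A_{W,E}(v)\geq 0.
\end{equation}
\end{definition}

\begin{definition}\label{models}
Let $(X,\Delta)$ be a projective $\qq$-factorial klt pair with a morphism to
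a projective variety $S$, such that $D=K_X+\Delta$ is big over $S$. Let
$(Y,\Delta_Y)$ be its canonical model over $S$. A \emph{marked model} is a map
$X\dashrightarrow V$ composed of finitely many (possibly zero) steps of a
$D$-MMP over $S$. Marked models are identified when they differ by an
isomorphism of the target. They form a set $\mathcal{M}$.

For a divisor $F$ on $X$ we write $F_V$ for its push-forward to $V$. This
induces a surjection $N^1(X/S)\to N^1(V/S)$. Each $(V,\Delta_V)$ is
$\qq$-factorial and klt, it has the same canonical model as $(X,\Delta)$, and
\begin{equation}\label{monotone}
A_X\leq A_V\leq A_Y .
\end{equation}
We call $V$ \emph{minimal} if $D_V$ is nef over $S$. In that case $A_V=A_Y$.
No step decreases a log discrepancy, and each step increases at least one.
Hence the models in a single MMP are distinct elements of $\mathcal{M}$.
\end{definition}

\begin{notation}\label{classes}
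For $V\in\mathcal{M}$, call an extremal ray of $\NE(V/S)$ \emph{relevant} if
it is $D_V$-negative, or if $V$ is minimal and the ray is $D_V$-trivial.
Relevant rays are generated by curves. For the second kind, write
$D_V\sim_{\qq,S}P+B$ with $P$ ample and $B$ effective. For small $s>0$ the
pair $(V,\Delta_V+sB)$ is klt, and $D_V+sB$ is negative on the non-zero
classes of the face $D_V^\perp\cap\NE(V/S)$. By the cone theorem, this face is
spanned by finitely many extremal rays, each generated by a curve.

The \emph{class} of a curve $C\subset V$ contracted over $S$ is the linear
function $F\mapsto F_V\cdot C$ on $N^1(X/S)$. The class of a relevant ray, or
of the step that it defines, is the class of a curve of minimal degree in the
ray. We denote by $\Gamma$ the set of classes of all relevant rays of all
$V\in\mathcal{M}$. For negative rays these are the extremal-ray functions
of~\cite{Has26}.
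\end{notation}

For a complex algebraic set $Z$, let $e(Z)\in\zz[t^{1/2}]$ be its
Hodge--Deligne polynomial with both variables set equal to $t^{1/2}$. If $Z$
is non-empty, the leading term of $e(Z)$ is a positive multiple of
$t^{\dim Z}$.

\begin{theorem}[\cite{Bat99}]\label{batyrev}
Let $(Y,\Delta_Y)$ be a projective klt pair. Let $W$ be a log resolution with
boundary $E_1+\dots+E_k$, and put $A_i=A_Y(E_i)$. For
$J\subset\{1,\dots,k\}$ let $E_J^\circ\subset W$ be the set of points that lie
on $E_i$ exactly for $i\in J$. Then
\[
e_{\rm st}(Y,\Delta_Y)=\sum_J e(E_J^\circ)\prod_{i\in J}\frac{t-1}{t^{A_i}-1}
\]
does not depend on $W$.
\end{theorem}

Let $x$ be a closed point of an $n$-dimensional klt pair $(V,\Delta_V)$. For
a valuation $v$ centered at $x$, put
\[
\vol_V(v)=\lim_{s\to\infty}\frac{n!}{s^n}
\dim\bigl(\mathcal{O}_{V,x}/\{f\mid v(f)\geq s\}\bigr).
\]
The \emph{local volume} $\hvol(x,V,\Delta_V)$ is the infimum of
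$A_V(v)^n\vol_V(v)$ over these valuations. By~\cite{LX20} this agrees with the
infimum over all real valuations. It equals $n^n$ at a smooth point with zero
boundary. Let $\pi_1^{\rm reg}(V,x)$ be the fundamental group of the smooth
locus of a small conical neighborhood of $x$.

\begin{theorem}[{\cite[Corollary 1.4]{XZ21}}]\label{xz}
The group $\pi_1^{\rm reg}(V,x)$ has order at most
$n^n/\hvol(x,V,\Delta_V)$. In particular, the same number bounds the Cartier
index at $x$ of every $\qq$-Cartier Weil divisor.
\end{theorem}

\begin{theorem}[{\cite[12.1.3 and 12.1.4]{KM92}}]\label{descent}
Let $f\colon Z\to V$ be a projective resolution of a projective variety with
rational singularities. A class in $H^2(Z,\qq)$ that vanishes on all curves
contracted by $f$ lies in $f^*H^2(V,\qq)$.
\end{theorem}

We use the boundedness of canonical models in the following form.

\begin{theorem}\label{bounded}
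Given $n,m,\epsilon,R$, there are a number $c\geq1$ and finitely many smooth
projective polarized families over smooth connected quasi-projective bases
with the following property. Let $(Y,\Delta_Y)$ be a projective
$\epsilon$-klt pair of dimension $n$ such that $m\Delta_Y$ is integral,
$D_Y=K_Y+\Delta_Y$ is ample, and $D_Y^n\leq R$. Then there are a log
resolution $\pi\colon Y'\to Y$ and a very ample divisor $H$ on $Y'$ such that:
\begin{enumerate}
\item $(Y',H)$ is a fiber of one of the families;
\item the boundary of $\pi$ has at most $c$ components, and the sum of their
log discrepancies is at most $c$;
\item $A_Y(F)>1$ for every divisor $F$ exceptional over $Y'$;
\item $\pi^*D_Y\cdot H^{n-1}\leq c$ and $|c\,\pi^*D_Y-H|_\qq\neq\emptyset$.
\end{enumerate}
\end{theorem}

\begin{proof}
These pairs are log birationally bounded by \cite[Theorem 1.3]{HMX14} and
\cite[Theorem 3.1]{HMX13}, hence bounded by \cite[Theorem 1.6]{HMX14}. By
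Noetherian induction it suffices to treat a dense open subset of the base of
a family in which the given pairs are dense. After a finite base change and
shrinking, the total space is a klt pair \cite[Proposition 2.4]{HX15} with
relatively ample log canonical divisor. Choose a log resolution of it on
which the components of the crepant boundary with positive coefficient are
disjoint \cite[Proposition 2.36]{KM98}, and choose a relatively very ample
divisor $H$. Shrink the base so that this is a log resolution on every fiber.
Then (1), (2), (3) and the degree bound hold. The last assertion follows from
Kodaira's lemma on the generic fiber, after shrinking again.
\end{proof}

\section{Proof of the Bounds}

We begin with three examples that illustrate the statements.

\begin{example}
Let $Y$ be smooth of dimension $n\geq3$ with $K_Y$ ample. Blow up a smooth
complete intersection curve of large genus. The resulting varieties lie in a
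single class $\mathcal{F}(n,1,\epsilon,K_Y^n,\rho(Y)+1)$, but their third
Betti numbers are unbounded. So the classes in Theorem~\ref{main} are not
bounded families in general.
\end{example}

\begin{example}
Blow up a point of a smooth $n$-fold, and then repeatedly blow up a point that
lies on all the exceptional divisors created so far. This can be done $n+1$
times in total. It gives equality in Theorem~\ref{relative}(1) for
$k\leq n+1$.
\end{example}

\begin{example}
Flips and singular models occur in Theorem~\ref{relative}. Subdivide the cone
$\langle e_1,e_2,e_3\rangle$ of $\cc^3$ into four cones by the rays $e_i+e_j$,
so that these three rays span the central cone. The resulting threefold $V$
has a point of type $\frac12(1,1,1)$. Blowing it up gives a log resolution
$X\to\cc^3$, and $X\to V$ is a step of the MMP. The relation
\[
2e_1+(e_2+e_3)=(e_1+e_2)+(e_1+e_3)
\]
and its permutations show that the next step must be a flip. The same
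construction can be made at a coordinate point of $\mathbb{P}^3$.
\end{example}

We now prove five lemmas. The first bounds discrepancies, the next two
reduce the theorems to counting $\Gamma$ and bound the values of its
elements, and the last two are used to count $\Gamma$ in the global case.

\begin{lemma}\label{gap}
Let $(Y,\Delta_Y)$ be a projective klt pair of dimension $n$. Suppose that, on
some log resolution, the log discrepancies of the boundary components have
sum $b$. Let $A_1\leq\dots\leq A_k$ be the log discrepancies of the boundary
components of any log resolution. Then
\[
A_j\leq n+b+A_1+\dots+A_{j-1},\qquad\text{hence}\qquad A_j\leq2^{j-1}(n+b).
\]
If $Y$ is smooth and $\Delta_Y=0$, then $A_j\leq n+\sum_{i<j}(A_i-1)$.
\end{lemma}

\begin{proof}
We work with rational functions in a fixed root of $t$, and measure degrees
in $t$ at infinity. In Theorem~\ref{batyrev}, a non-empty stratum $E_J^\circ$
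has dimension $n-|J|$. Its term therefore has positive leading coefficient and
degree $n-\sum_{i\in J}A_i$.

Let $T$ be the sum of the terms with $J\not\subset\{1,\dots,j-1\}$. Each of
them has degree at most $n-A_j$, with equality for $J=\{j\}$. Leading
coefficients cannot cancel, so $T\neq0$ and $\deg T=n-A_j$. On the other hand,
\[
T=e_{\rm st}(Y,\Delta_Y)-\sum_{J\subset\{1,\dots,j-1\}}e(E_J^\circ)
\prod_{i\in J}\frac{t-1}{t^{A_i}-1}.
\]
Compute $e_{\rm st}(Y,\Delta_Y)$ on the first resolution, whose log
discrepancies we call $b_l$. We see that
\[
T\cdot\prod_l(t^{b_l}-1)\cdot\prod_{i<j}(t^{A_i}-1)
\]
is a non-zero polynomial in a root of $t$. Its degree
$n-A_j+b+\sum_{i<j}A_i$ is therefore non-negative.

If $Y$ is smooth and $\Delta_Y=0$, then $e_{\rm st}=e(Y)$ is a polynomial in
$t^{1/2}$ and the $A_i$ are integers. It is then enough to multiply $T$ by the
polynomial $\prod_{i<j}(t^{A_i}-1)/(t-1)$, which gives the last assertion.
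\end{proof}

The argument for the next lemma is adapted from~\cite{Has26}. The use of
strictly decreasing scaling numbers also appears in~\cite{TF26}.

\begin{lemma}\label{count}
In the setting of Notation~\ref{classes}, if $|\Gamma|\leq g$ then
$|\mathcal{M}|\leq2^g(g+1)^g$.
\end{lemma}

\begin{proof}
Ampleness is understood over $S$.

\emph{Step 1: a minimal model is determined by the set of classes of its
relevant rays.} Let $V$ and $V'$ be minimal models with the same set. Both
contract exactly the divisors $F$ on $X$ with $A_X(F)<A_Y(F)$, so
$V\dashrightarrow V'$ is small. Let $P$ be a divisor on $X$ with $P_V$ ample.
Then $P_{V'}$ is positive on all extremal rays of the face
$D_{V'}^\perp\cap\NE(V'/S)$. So for $l\gg0$ both $(P+lD)_{V'}$ and $(P+lD)_V$
are ample, and $V\dashrightarrow V'$ is an isomorphism. Hence there are at
most $2^g$ minimal models.

\emph{Step 2: a step $V\dashrightarrow V^+$ is determined by $V^+$ and its
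class $\gamma$.} Suppose that the step contracts a divisor $E$. Then
$\gamma(E)<0$, and $\gamma$ vanishes on the other divisors contracted by
$X\dashrightarrow V^+$. For a flip, $\gamma$ vanishes on all of these
divisors. So $(V^+,\gamma)$ determines the type of the step, and in the
divisorial case it determines $E$. In that case $-E_V$ is ample over $V^+$, so
$V$ is the relative $\operatorname{Proj}$ over $V^+$ of the algebra of
valuation ideals of $\ord_E$.

Suppose that the step is a flip over $Z$. The kernel of $\gamma$ consists of
the classes whose transforms on $V$ come from $Z$, and $D$ is positive on the
flipped curves. Thus $V^+\to Z$ contracts exactly the curves whose class is a
positive multiple of $-\gamma$. This determines $Z$, and hence
$V=\operatorname{Proj}_Z\bigoplus_l\mathcal{O}_Z(\lfloor-lD_Z\rfloor)$.

In both cases, no curve on $V^+$ has as its class a positive multiple of
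$\gamma$. In the divisorial case this is because $\gamma(E)\neq0$. For a flip
it is because $\gamma$ is negative on the ample classes of $V^+$.

\emph{Step 3: every $V\in\mathcal{M}$ reaches a minimal model in at most $g$
steps.} Consider the elements $\gamma\in\Gamma$ that factor through
$N^1(V/S)$ and satisfy $\gamma(D)<0$. Choose an ample $\qq$-divisor $P$ on $V$
such that $(V,\Delta_V+P)$ is klt, $D_V+P$ is ample, and the ratios
$\gamma(P)/\gamma(D)$ differ for non-proportional $\gamma$. The last condition
excludes only finitely many hyperplanes.

Run the MMP on $V$ with scaling of $P$. Let $\gamma_1,\gamma_2,\dots$ be the
classes of its steps. The scaling numbers $t_i=-\gamma_i(D)/\gamma_i(P)$ are
non-increasing. If $t_i=t_{i+1}$, then $\gamma_{i+1}$ is a positive multiple
of $\gamma_i$, which Step 2 excludes. So the $t_i$ decrease strictly and the
$\gamma_i$ are distinct. The program stops after at most $g$ steps. It stops
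at a minimal model, because $D$ is big over $S$.

By Steps 2 and 3, every element of $\mathcal{M}$ is determined by a minimal
model and a word of length at most $g$ in the alphabet $\Gamma$.
\end{proof}

\begin{lemma}\label{length}
Let $\gamma$ be the class of a relevant ray of $V\in\mathcal{M}$, and let
$n=\dim X$. Let $G\equiv_S D$ be an effective $\qq$-divisor such that
$(V,\Delta_V+\eta G_V)$ is klt, where $\eta>0$. Then $|\gamma(F)|\leq2n/\eta$
for every $\qq$-divisor $F$ with $0\leq F\leq G$.
\end{lemma}

\begin{proof}
The pair $(V,\Delta_V+\eta F_V)$ is klt. If the ray is negative for this pair,
then by~\cite{Kaw91} it contains a curve on which $D_V+\eta F_V$ has degree at
least $-2n$. The same then holds for a curve of minimal degree in the ray. So
$\gamma(D+\eta F)\geq-2n$ in all cases. Since $\gamma(D)\leq0$, we get
$\gamma(F)\geq-2n/\eta$. Applying this to $G-F$ gives
$\gamma(F)\leq\gamma(D)+2n/\eta\leq2n/\eta$.
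\end{proof}

\begin{lemma}\label{integral}
Let $V$ be a projective $\qq$-factorial variety with rational singularities.
Suppose that the order of $\pi_1^{\rm reg}(V,x)$ divides $I$ for every $x$.
Let $f\colon Z\to V$ and $h\colon Z\to Y'$ be birational morphisms, with $Z$
and $Y'$ smooth and projective. For every curve $C\subset V$, the linear
function
\[
\alpha\longmapsto I\,(f_*h^*\alpha)\cdot C
\]
on $N^1(Y')$, seen as an element of $N_1(Y')_\qq\subset H_2(Y',\qq)$, lies in
the image of $H_2(Y',\zz)$.
\end{lemma}

\begin{proof}
Recall that numerical and homological equivalence agree for $1$-cycles with
rational coefficients on a smooth projective variety. Since $V$ is
$\qq$-factorial, the $f$-exceptional divisors form a basis of $N^1(Z/V)$. So
there is a $1$-cycle $\widetilde C$ on $Z$, with rational coefficients, which
is orthogonal to these divisors and satisfies $f_*\widetilde C=C$. The
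function in the statement is then given by $I\,h_*\widetilde C$. We must show
that $I\,h^*\alpha\cdot\widetilde C$ is an integer for every
$\alpha\in H^2(Y',\zz)$, algebraic or not.

Choose an $f$-exceptional $\qq$-divisor $F$ such that $h^*\alpha+F$ vanishes on
the curves contracted by $f$. By Theorem~\ref{descent} we have
$h^*\alpha+F=f^*\alpha_V$ with $\alpha_V\in H^2(V,\qq)$, and so
$h^*\alpha\cdot\widetilde C=\alpha_V\cdot C$. The map $f$ is an isomorphism
over the complement of a closed subset of codimension at least two. Removing
such a subset does not change $H^2(V^{\rm sm},\zz)$. Hence
$\alpha_V|_{V^{\rm sm}}$ is the image of a class
$\beta\in H^2(V^{\rm sm},\zz)$.

Let $U$ be a small contractible conical neighborhood of a point of $V$. Then
$U^{\rm sm}$ is connected, and the order of its fundamental group divides $I$.
So $H^1(U^{\rm sm},\zz)=0$, and $I$ kills the torsion of
$H^2(U^{\rm sm},\zz)$. The class $\beta|_{U^{\rm sm}}$ is torsion, because
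$\alpha_V|_U=0$. The Leray spectral sequence of the inclusion
$j\colon V^{\rm sm}\to V$ gives an exact sequence
\[
0\to H^2(V,\zz)\to H^2(V^{\rm sm},\zz)\to H^0(V,R^2j_*\zz),
\]
and we have just shown that $I\beta$ maps to zero on the right. Therefore
$I\alpha_V$ is the image of an integral class on $V$, and
$I\alpha_V\cdot C\in\zz$.
\end{proof}

\begin{lemma}\label{lattice}
Let $\mathcal{Y}\to T$ be a smooth projective family of $n$-folds, with
$n\geq2$, over a smooth connected quasi-projective base. Let $H$ be relatively
ample and let $d>0$. The number of classes $\zeta$ in the image of
$H_2(Y_t,\zz)\to H_2(Y_t,\rr)$ that can be written as
\[
\zeta=\xi_1-\xi_2,\qquad\xi_i\in\NE(Y_t),\qquad H\cdot(\xi_1+\xi_2)\leq d,
\]
is bounded independently of $t\in T$.
\end{lemma}

\begin{proof}
Let $L\colon H^2(Y_t,\qq)\to H_2(Y_t,\qq)$ be the hard Lefschetz isomorphism
given by $H^{n-2}$. It maps $N^1(Y_t)_\qq$ onto $N_1(Y_t)_\qq$. The bilinear
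form $B(\zeta,\zeta')=(L^{-1}\zeta)\cdot\zeta'$ defines a monodromy invariant
class in $H^4(Y_t\times Y_t,\qq)$. By the global invariant cycle theorem
\cite[4.1.1]{Del71}, this class is the restriction of the class of a closed
$4$-form $\theta$ on a smooth projective compactification $\mathcal{Z}$ of
$\mathcal{Y}\times_T\mathcal{Y}$.

Fix a K\"ahler form $\omega$ on $\mathcal{Z}$ in an ample class. By
compactness there is $c_0$ such that
$|\int_\Sigma\theta|\leq c_0\int_\Sigma\omega^2$ for every complex surface
$\Sigma\subset\mathcal{Z}$. Choose $l$ such that $l(H_1+H_2)-[\omega]$ is ample
over $T$, where $H_1$ and $H_2$ are the pull-backs of $H$. Taking for $\Sigma$
a product of two curves in $Y_t$, and passing to sums and limits, we get
\[
|B(\xi,\xi')|\leq2c_0l^2\,(H\cdot\xi)(H\cdot\xi')
\qquad\text{for all }\xi,\xi'\in\NE(Y_t).
\]

By the Hodge index theorem, the quadratic form
$Q(\zeta)=2(H\cdot\zeta)^2/H^n-B(\zeta,\zeta)$ is positive definite on
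$N_1(Y_t)_\rr$. On the classes in the statement, $Q$ is bounded above
independently of $t$. Since $Q$ is rational and locally constant in $t$, its
values on integral classes have a common denominator independent of $t$. So
these classes are uniformly separated points of a ball of bounded radius, in a
Euclidean space of dimension at most $b_2(Y_t)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{relative}]
Part (1) is the last assertion of Lemma~\ref{gap}, since $A_i=a_i+1$. By
\eqref{snc} with $W=X$ it gives $A_Y\leq MA_X$. Take $S=Y$ and let
$V\in\mathcal{M}$. Then $A_Y\leq MA_V$ by \eqref{monotone}.

Let $v$ be centered at a closed point $x\in V$, and let $y\in Y$ be the image
of $x$. Since $\mathcal{O}_{Y,y}\subset\mathcal{O}_{V,x}$, we have
$\vol_V(v)\geq\vol_Y(v)$. Hence
\[
A_V(v)^n\vol_V(v)\geq M^{-n}A_Y(v)^n\vol_Y(v)\geq M^{-n}n^n .
\]
Theorem~\ref{xz} now gives (2).

Put $G=\sum a_iE_i\equiv_Y K_X$. For every $v$ we have
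$v(G_V)=A_Y(v)-A_V(v)<MA_V(v)$, so $(V,\frac1M G_V)$ is klt. Since $E_i\leq G$,
Lemma~\ref{length} gives $|\gamma(E_i)|\leq2nM$ for all $\gamma\in\Gamma$. By
(2), the numbers $(M^n)!\,\gamma(E_i)$ are integers. The $E_i$ span $N^1(X/Y)$,
so $|\Gamma|\leq g$. Part (3) follows from Lemma~\ref{count}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $(X,\Delta)\in\mathcal{F}(n,m,\epsilon,R,\rho)$, and take $S$ to be a
point. A \emph{constant} will mean a positive number that depends only on
$n,m,\epsilon,R,\rho$. By \eqref{monotone} the canonical model $(Y,\Delta_Y)$
is $\epsilon$-klt, so Theorem~\ref{bounded} provides $c$,
$\pi\colon Y'\to Y$ and $H$. We may take $c$ to be an integer. The theorem
will follow from three claims.

\begin{claim}\label{ratio}
There is a constant $\delta$ such that $A_V\geq\delta A_Y$ for all
$V\in\mathcal{M}$.
\end{claim}

\begin{claim}\label{index}
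There are constants $\eta$ and $I\in\zz$ such that, for all
$V\in\mathcal{M}$, the pair $(V,\Delta_V+\eta G_V)$ is klt for every
$G\in|D|_\qq$, the order of $\pi_1^{\rm reg}(V,x)$ divides $I$ for every
$x\in V$, and $IF$ is Cartier for every Weil divisor $F$ on $V$.
\end{claim}

\begin{claim}\label{finite}
The cardinality of $\Gamma$ is at most a constant.
\end{claim}

\begin{proof}[Proof of Claim~\ref{ratio}]
Let $W$ be a log resolution of $X\dashrightarrow Y$ with $\rho(W)\leq\rho$, and
let $\sum E_i$ be its boundary. The divisors on $W$ that are exceptional over
$Y$ are linearly independent in $N^1(W)$, and $\Delta_Y$ has at most $c$
components. So there are at most $\rho+c$ divisors $E_i$. Lemma~\ref{gap},
applied to $Y'$ and $W$, gives
\[
A_Y(E_i)\leq M':=2^{\rho+c}(n+c).
\]
Since $A_X(E_i)>\epsilon$, formula \eqref{snc} gives
$A_X\geq(\epsilon/M')A_Y$. By \eqref{monotone} we may take
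$\delta=\epsilon/M'$.
\end{proof}

\begin{proof}[Proof of Claim~\ref{index}]
Let $G\in|D|_\qq$. By Theorem~\ref{bounded}(4), the divisor $\pi^*G_Y$ has
multiplicity at most $c$ at every point. So $(Y',\frac1c\pi^*G_Y)$ is log
canonical, that is, $v(G_Y)\leq c\,A_{Y',0}(v)$ for all $v$. Formula
\eqref{snc} for the resolution $Y'$ of $Y$ gives $A_Y\geq\epsilon A_{Y',0}$.

The divisors $G_V-D_V$ and $G_Y-D_Y$ are the same rational multiple of the
divisor of the same rational function. Hence
$v(G_V)-v(G_Y)=A_Y(v)-A_V(v)$. Together with Claim~\ref{ratio}, this gives
\[
v(G_V)\leq\Bigl(1+\frac c\epsilon\Bigr)A_Y(v)
\leq\frac1\delta\Bigl(1+\frac c\epsilon\Bigr)A_V(v).
\]
So there is a rational constant $\eta$ such that
\begin{equation}\label{lct}
2\eta\,v(G_V)\leq A_V(v)\qquad\text{for all $v$ and all }G\in|D|_\qq .
\end{equation}
This proves the first assertion.

Let $v$ be centered at a closed point $x\in V$, and let $\lambda>0$ satisfy
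$\lambda^n\vol_V(v)<\vol(D)$. For large and divisible $l$, a dimension count
gives a non-zero section in $H^0(V,lD_V)=H^0(X,lD)$ that vanishes on $V$ to
order at least $l\lambda$ along $v$. By \eqref{lct} we get
$A_V(v)\geq2\eta\lambda$. Theorem~\ref{bounded}(4) gives $\vol(D)\geq c^{-n}$.
Therefore
\[
\hvol(x,V,\Delta_V)\geq(2\eta)^n\vol(D)\geq(2\eta/c)^n .
\]
By Theorem~\ref{xz} we may take $I=r!$, where
$r=\lceil(nc/2\eta)^n\rceil$.
\end{proof}

\begin{proof}[Proof of Claim~\ref{finite}]
Let $\tau$ be the operation of pulling back a divisor from $Y'$ to a common
resolution of $Y'$ and $X$, and then pushing it forward to $X$. It preserves
effectivity, and it induces a linear map $N^1(Y')\to N^1(X)$. Let
$F_1,\dots,F_s$ be the prime divisors on $X$ that are exceptional over $Y'$.
They are also exceptional over $Y$, so $s\leq\rho$. The space $N^1(X)$ is
spanned by the $F_i$ and the image of $\tau$. Thus it suffices to bound the
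number of possibilities for each $\gamma(F_i)$ and for $\gamma\circ\tau$, as
$\gamma$ runs over $\Gamma$.

By Theorem~\ref{bounded}(3) we have $A_Y(F_i)>1\geq A_X(F_i)$. Both log
discrepancies lie in $\frac1{mI}\zz$. For $A_Y$ this follows by applying
Claim~\ref{index} to a minimal model, which exists by~\cite{BCHM}. Every
$G\in|D|_\qq$ contains $F_i$ with coefficient at least
$A_Y(F_i)-A_X(F_i)\geq\frac1{mI}$. By Lemma~\ref{length} and
Claim~\ref{index},
\[
|\gamma(F_i)|\leq\frac{2nmI}{\eta}\qquad\text{and}\qquad I\gamma(F_i)\in\zz .
\]
So the number of possibilities for $\gamma(F_i)$ is at most a constant.

Now regard $\gamma'=\gamma\circ\tau$ as an element of $N_1(Y')_\rr$. Let
$\alpha$ be a $\qq$-divisor on $Y'$ such that $H+\alpha$ and $H-\alpha$ are
ample. Choose $B_\pm\in|H\pm\alpha|_\qq$. By Theorem~\ref{bounded}(4), some
member of $|\pi^*D_Y|_\qq$ is at least $\frac1{2c}(B_++B_-)$. The divisor
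$D-\tau(\pi^*D_Y)$ is effective by \eqref{monotone}. Hence some $G\in|D|_\qq$
satisfies $G\geq\frac1{2c}\tau(B_\pm)$, and Lemma~\ref{length} gives
$|\gamma'(H\pm\alpha)|\leq4nc/\eta$. By continuity,
\[
|\gamma'(\alpha)|\leq4nc/\eta\qquad\text{for all }\alpha\in N^1(Y')_\rr
\text{ with }H\pm\alpha\text{ nef}.
\]
The set of these $\alpha$ is the polar of the compact convex set
\[
\{\xi_1-\xi_2\mid\xi_i\in\NE(Y'),\ H\cdot(\xi_1+\xi_2)\leq1\}.
\]
By the bipolar theorem, $\gamma'=\xi_1-\xi_2$ with $\xi_i\in\NE(Y')$ and
$H\cdot(\xi_1+\xi_2)\leq4nc/\eta$.

Let $\gamma$ be the class of the curve $C\subset V$, and let $f\colon Z\to V$,
$h\colon Z\to Y'$ be a common resolution. Since $X\dashrightarrow V$ extracts
no divisors, $\gamma'(\alpha)=(f_*h^*\alpha)\cdot C$. By Claim~\ref{index} and
Lemma~\ref{integral}, the class $I\gamma'$ is integral. Apply
Lemma~\ref{lattice}, with $d=4ncI/\eta$, to the finitely many families of
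Theorem~\ref{bounded}. It shows that the number of possibilities for $\gamma'$
is at most a constant.
\end{proof}

By Claim~\ref{finite} and Lemma~\ref{count}, the cardinality of $\mathcal{M}$
is at most an integer constant $N_0$. The models in an MMP are distinct, so
every MMP has fewer than $N_0$ steps. By Claim~\ref{index}, the theorem holds
with $N=N_0I$.
\end{proof}

\begin{remark}\label{last}
The resolution $W$ was used only to prove Claim~\ref{ratio} and to bound $s$.
The divisors $F_i$ are all contracted on a minimal model, so $s<\rho(X)$ in
any case. Hence Theorem~\ref{main} remains true, with $N$ depending also on
$\delta$, if the condition on the log resolution is replaced by the two
conditions $\rho(X)\leq\rho$ and $A_X\geq\delta A_Y$. To bound the MMP of a
smooth variety of general type by its dimension, volume and Picard number
alone, it would be enough to bound $\delta$ from below in these terms.
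\end{remark}

\end{document}
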